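# SYMMETRIC POWERS OF DEGENERATIONS AND MOTIVIC ZETA FUNCTIONS OF FANO HYPERSURFACES

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the motivic volume, together with its monodromy action, commutes with symmetric powers. This gives a degeneration criterion for the symmetric powers of a variety to be pairwise not stably birational and for its Kapranov zeta function to be irrational. The criterion uses no differential forms and applies to rationally connected varieties. We verify it for very general quartic fourfolds and fivefolds, and for very general hypersurfaces of dimension at least four whose degree exceeds a bound logarithmic in the dimension.

**Contents**

1. Introduction
2. Background on the motivic volume
3. The volume of a symmetric power
4. Stable birational perspective
5. Fano hypersurfaces

## 1 Introduction

Symmetric powers are the simplest parameter spaces of points on a variety. For a curve, the large symmetric powers are projective bundles over the Jacobian. They are therefore stably birational to one another, and their generating series in the Grothendieck ring is rational. Both properties can fail in higher dimension, and the classical obstructions come from differential forms. These obstructions vanish on rationally connected varieties, and in particular on Fano hypersurfaces.

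We approach the Fano case by degeneration. The main step is to compute the limit of the symmetric powers of a family from the limit of the family itself.

### 1.1 Basic setup

Throughout, $k$ is algebraically closed of characteristic zero. We write $\mathbf K(\mathrm{Var}_k)$ for the Grothendieck ring of varieties and $\mathbb L$ for the class of the affine line. The *Kapranov zeta function* of a quasi-projective variety $X$ is
$$\zeta_X(q)=\sum_{n\geq0}[\operatorname{Sym}^nX]\,q^n .$$
It extends to all classes $a$ in the Grothendieck ring by the rule $\zeta_{a+b}=\zeta_a\zeta_b$.

A power series over a ring is *pointwise rational* if its image under every homomorphism to a field is rational. This is the weakest of the notions of rationality in [LL04]. We call a series *irrational* if it is not pointwise rational.

Let $K=\bigcup_r k((t^{1/r}))$, with valuation ring $R$ and valuation $\operatorname{val}$, and let $\hat\mu=\operatorname{Gal}(K/k((t)))$. The *motivic volume* is a ring homomorphism
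$$\operatorname{Vol}\colon\mathbf K(\mathrm{Var}_K)\longrightarrow\mathbf K(\mathrm{Var}_k).$$
Suppose that $X$ has a proper strictly semistable model with special fibre $\bigcup E_i$. Let $E_J^\circ$ be the set of points lying on exactly the components indexed by $J$. Then, by [NS, NP],
$$\operatorname{Vol}[X]=\sum_{J\neq\emptyset}(1-\mathbb L)^{|J|-1}[E_J^\circ].\tag{1.1.1}$$
A refinement, defined on semialgebraic sets and recording the action of $\hat\mu$, is recalled in Section 2.

### 1.2 Previous work in this area

Kapranov [Kap] proved that the zeta function of a curve is rational. Larsen and Lunts [LL03, LL04] showed that a complex surface has rational zeta function exactly when its Kodaira dimension is negative. Shein [Sh] extended the irrationality statement to all smooth complex projective varieties of dimension at least two which have non-negative Kodaira dimension or a nonzero form of positive even degree. Vakil and Wood [VW] raised the question of the stabilisation of symmetric powers. Litt [Li] showed that their stable birational types need not stabilise for surfaces. None of these results applies to a rationally connected variety.

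The motivic volume goes back to the nearby fibre of Denef and Loeser [DL] and to the integration theory of Hrushovski and Kazhdan [HK]. Nicaise and Shinder [NS] used it to specialise stable birational types. Nicaise and Ottem [NO] combined it with tropical degenerations to prove the stable irrationality of many hypersurfaces. Davison and Meinhardt [DM] studied symmetric powers of vanishing cycles, where a function $f$ is replaced by $\sum f(x_i)$ on the symmetric power of the total space. This is a different operation from the fibrewise symmetric power considered here.

### 1.3 Main results

Our first result holds for arbitrary degenerations, with no smoothness or properness assumption.

**Theorem 1.3.1.** *For every semialgebraic set $S$ over $k((t))$, we have*
$$\sum_{n\geq0}\operatorname{Vol}(\operatorname{Sym}^nS)\,q^n=\zeta_{\operatorname{Vol}(S)}(q)$$
*over the $\hat\mu$-equivariant Grothendieck ring. In particular, $\operatorname{Vol}(\zeta_a)=\zeta_{\operatorname{Vol}(a)}$ for every $a\in\mathbf K(\mathrm{Var}_K)$.*

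For a smooth connected projective $k$-variety $Y$, put $\varepsilon(Y)=1$ if $Y$ admits an integral decomposition of the diagonal, and $\varepsilon(Y)=0$ otherwise. This extends to a ring homomorphism $\varepsilon\colon\mathbf K(\mathrm{Var}_k)\to\mathbb Z$ (see Section 4.2).

**Theorem 1.3.2.** *Let $X$ be a smooth connected projective $K$-variety such that $\varepsilon(\operatorname{Vol}[X])\geq2$. Then:*

1. *the varieties $\operatorname{Sym}^nX$, for $n\geq0$, are pairwise not stably birational;*
2. *the series $\zeta_X(q)$ is irrational, even modulo $\mathbb L$.*

By (1.1.1), the hypothesis holds for instance when $X$ has a semistable degeneration into two rational components whose intersection is connected and has no decomposition of the diagonal.

We call a complex hypersurface *very general* if it has an equation whose coefficients are algebraically independent over $\mathbb Q$.

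**Theorem 1.3.3.** *Let $X\subset\mathbb P^{N+1}_{\mathbb C}$ be a very general hypersurface of degree $d$ and dimension $N\geq4$. Assume that*
$$d=4\ \text{ and }\ N\leq5,\qquad\text{or}\qquad d\geq5\ \text{ and }\ N\leq d\cdot2^{d-5}+1.$$
*Then the symmetric powers of $X$ are pairwise not stably birational, and $\zeta_X(q)$ is irrational, even modulo $\mathbb L$.*

These hypersurfaces are Fano when $d\leq N+1$. The theorem covers quintics up to dimension $6$, sextics up to dimension $13$ and septics up to dimension $29$.

**Application to Hilbert schemes.** Theorem 1.3.1 also determines the volume of the Hilbert schemes of points on a degeneration of any dimension. The formula is given in Corollary 3.4.2.

**Scope of the method.** We obtain no statement on Fano threefolds, or on rationality after inverting $\mathbb L$. The criterion cannot apply to cubic hypersurfaces, as explained in Remark 4.3.1.

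### 1.4 Organisation

Section 2 recalls the motivic volume and the tropical Fubini theorem. In Section 3 we prove Theorem 1.3.1. In Section 4 we pass to stable birational types and deduce Theorem 1.3.2. Section 5 constructs the degenerations needed for Theorem 1.3.3.

## 2 Background on the motivic volume

We follow the formulation of the theory of [HK] given by Nicaise and Payne [NP].

### 2.1 Grothendieck rings and zeta functions

**The equivariant ring.** The ring $\mathbf K^{\hat\mu}(\mathrm{Var}_k)$ is generated by quasi-projective varieties on which $\hat\mu$ acts through a finite quotient. We impose the scissor relations, and the relation $[Y\times V]=[Y]\mathbb L^{\dim V}$ for linear representations $V$. An equivariant vector bundle is piecewise trivialised by eigensections. Hence a bundle of rank $r$ over $Y$ has class $[Y]\mathbb L^r$.

Let $\lambda$ be a partition of $n$ with $r$ parts. We write $\operatorname{Conf}_\lambda(Y)$ for the space of $r$-tuples of distinct points of $Y$, divided by the permutations which preserve $(\lambda_1,\dots,\lambda_r)$. Sorting cycles by their multiplicities gives
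$$[\operatorname{Sym}^nY]=\sum_{\lambda\vdash n}[\operatorname{Conf}_\lambda(Y)].\tag{2.1.1}$$
The next lemma is the equivariant form of an observation of Totaro [Gö, Lemma 4.4].

**Lemma 2.1.1.** *The zeta function is well defined on $\mathbf K^{\hat\mu}(\mathrm{Var}_k)$, and $\zeta_{\mathbb La}(q)=\zeta_a(\mathbb Lq)$.*

*Proof.* A cycle on $Y\sqcup Y'$ is a pair of cycles, so the scissor relations are respected. Let $V$ be a representation of dimension one. The elementary symmetric functions identify each $\operatorname{Sym}^{\lambda_i}V$ with a linear representation of dimension $\lambda_i$. The part of $\operatorname{Sym}^n(Y\times V)$ over $\operatorname{Conf}_\lambda(Y)$ is therefore piecewise isomorphic to an equivariant vector bundle of rank $n$. Thus
$$[\operatorname{Sym}^n(Y\times V)]=\mathbb L^n[\operatorname{Sym}^nY].$$
Every representation is a sum of characters, so both assertions follow. ∎

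**Semialgebraic sets.** Let $X$ be a variety over $k((t))$. A subset of $X(K)$ is *semialgebraic* if it is a finite Boolean combination of sets $\{\operatorname{val}f\geq\operatorname{val}g\}$, where $f,g$ are regular functions on an affine open subset of $X$. A map is semialgebraic if its graph is.

By quantifier elimination, any set or map defined by a first-order formula in the language of valued fields, with parameters in $k((t))$, is semialgebraic. This covers all the sets and maps constructed below. We write $\mathbf K(\mathrm{VF})$ for the Grothendieck ring of semialgebraic sets up to semialgebraic bijection.

We may always take $X$ quasi-projective. For $S\subset X(K)$, let $\operatorname{Sym}^nS\subset(\operatorname{Sym}^nX)(K)$ be the image of $S^n$. This construction respects semialgebraic bijections, and
$$\operatorname{Sym}^n(S\sqcup S')\cong\bigsqcup_{i+j=n}\operatorname{Sym}^iS\times\operatorname{Sym}^jS'.\tag{2.1.2}$$

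### 2.2 Tropicalisation and volume

Let $\operatorname{trop}\colon(K^\times)^v\to\mathbb Q^v$ be the coordinatewise valuation. A subset of $\mathbb Q^v$ is *constructible* if it is a finite Boolean combination of rational polyhedra.

The *bounded Euler characteristic* $\chi'$ is the unique additive function on constructible sets which takes the value $1$ on every nonempty closed polyhedron. It is multiplicative and invariant under injective affine maps. It takes the value $-1$ on a bounded open interval and $0$ on an open half-line.

By a *smooth model* we mean a smooth finitely presented $R$-scheme $\mathcal X$ whose generic fibre is defined over $k((t))$. We require that the Galois action extend to $\mathcal X$, and that $\mathcal X$ be covered by invariant affine open subsets.

**Theorem 2.2.1** ([HK]; [NP, Section 2]). *The ring $\mathbf K(\mathrm{VF})$ is generated by the sets $\mathcal X(R)$, for smooth models $\mathcal X$, and the sets $\operatorname{trop}^{-1}(\Gamma)$, for constructible $\Gamma\subset\mathbb Q^v$. There is a ring homomorphism $\operatorname{Vol}\colon\mathbf K(\mathrm{VF})\to\mathbf K^{\hat\mu}(\mathrm{Var}_k)$ such that*
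$$\operatorname{Vol}(\mathcal X(R))=[\mathcal X_k],\qquad\operatorname{Vol}(\operatorname{trop}^{-1}(\Gamma))=\chi'(\Gamma)(\mathbb L-1)^v.$$

The homomorphism of Section 1.1 is obtained by forgetting the action and passing to the limit over the fields $k((t^{1/r}))$. It sends $[Y_K]$ to $[Y]$ for every $k$-variety $Y$. In particular, it sends $\mathbb L$ to $\mathbb L$.

A function on $\mathbb Q^v$ is *constructible* if it is constant on the pieces of a finite constructible partition. Its integral is the sum of its values weighted by $\chi'$ of the pieces. We use the tropical Fubini theorem in the following form, obtained by applying it to the graph of a map.

**Theorem 2.2.2** ([NP, Section 3]). *Let $g\colon S\to(K^\times)^v$ be semialgebraic, and let $S_w$ be the fibre of $\operatorname{trop}\circ g$ over $w$. Then $w\mapsto\operatorname{Vol}(S_w)$ is constructible and*
$$\operatorname{Vol}(S)=\int_{\mathbb Q^v}\operatorname{Vol}(S_w)\,d\chi'(w).$$

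## 3 The volume of a symmetric power

In this section we divide a semialgebraic set into open balls. We show that the cycles having two distinct points in one ball contribute nothing to the volume. We then count the remaining cycles according to their tropical positions.

### 3.1 Coordinates and balls

**Lemma 3.1.1.** *The additive group $\mathbf K(\mathrm{VF})$ is generated by sets*
$$S=\mathcal X(R)\times\operatorname{trop}^{-1}(\Gamma),\qquad\Gamma\subset\mathbb Q^v,$$
*where $\mathcal X$ is an invariant open subset of an affine smooth model and has an étale map*
$$(t^{-a_1}f_1,\dots,t^{-a_u}f_u)\colon\mathcal X\longrightarrow\mathbb A^u_R,$$
*with $a_i\in\mathbb Q$ and with the functions $f_i$ defined over $k((t))$.*

*Proof.* Both types of generator in Theorem 2.2.1 are closed under products. So the sets $\mathcal X(R)\times\operatorname{trop}^{-1}(\Gamma)$ generate additively.

Every function on an affine smooth model is a finite sum of eigenfunctions for $\hat\mu$, and these have the form $t^{-a}f$ with $f$ defined over $k((t))$. Near any point of the special fibre we may choose étale coordinates among them. The locus where the chosen functions are étale coordinates is open and invariant. We cover the special fibre by finitely many such open sets and apply inclusion and exclusion. ∎

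Both sides of Theorem 1.3.1 turn sums into products, by (2.1.2) and Lemma 2.1.1. It therefore suffices to treat a set $S$ as in Lemma 3.1.1, which we now fix.

Let $y_1,\dots,y_v$ be the coordinates on the torus and put
$$\phi=(f_1,\dots,f_u,y_1,\dots,y_v).$$
We say that $p,p'\in S$ lie in the same *ball* if they have the same reduction in $\mathcal X_k$ and $\operatorname{val}(y_j(p')/y_j(p)-1)>0$ for all $j$. This is a semialgebraic equivalence relation.

Set $r_i=a_i$ for $i\leq u$, and $r_{u+j}=\operatorname{val}y_j$. These functions are constant on each ball. Since $R$ is henselian, $\phi$ maps the ball containing $p$ bijectively onto the open polydisc
$$\{z\in K^{u+v}:\operatorname{val}(z_i-\phi_i(p))>r_i(p)\text{ for all }i\}.$$

**Definition 3.1.2.** A cycle is *separated* if its support has at most one point in each ball. Multiplicities are allowed. We write $C_n(S)\subset\operatorname{Sym}^nS$ for the set of separated cycles.

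### 3.2 Rescaling inside the balls

The next proof integrates a periodic function over an open half-line. Nicaise and Payne [NP] use this device for torus actions. Here the periodicity comes from contracting the points in each ball towards their barycentre.

**Proposition 3.2.1.** *We have $\operatorname{Vol}(\operatorname{Sym}^nS)=\operatorname{Vol}(C_n(S))$.*

*Proof.* Let $\xi=p_1+\dots+p_n$. For each $\alpha$, let $c_\alpha\in K^{u+v}$ be the mean of the vectors $\phi(p_\beta)$ for which $p_\beta$ lies in the ball of $p_\alpha$. As $k$ has characteristic zero, $c_\alpha$ lies in the corresponding polydisc. Define
$$h(\xi)=\min_{\alpha,i}\big(\operatorname{val}(\phi_i(p_\alpha)-c_{\alpha,i})-r_i(p_\alpha)\big)\in\mathbb Q_{>0}\cup\{\infty\}.$$
Then $h(\xi)=\infty$ exactly when $\xi$ is separated.

We first check that Theorem 2.2.2 applies to $h$ on the complement of $C_n(S)$. Choose an integer $M>0$ such that all $Ma_i$ are integers. Put $\rho_i=t^{Ma_i}$ for $i\leq u$ and $\rho_{u+j}=y_j^M$. Consider the $\nu=n(u+v)$ elements
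$$\big(\phi_i(p_\alpha)-c_{\alpha,i}\big)^M/\rho_i(p_\alpha).$$
Their elementary symmetric functions $e_1,\dots,e_\nu$ are semialgebraic functions of $\xi$. The Newton polygon gives
$$Mh=\min_l\ \operatorname{val}(e_l)/l.$$
Let $g=e_l^{\nu!/l}$, where $l$ is the least index attaining the minimum. Then $g$ is a semialgebraic map to $K^\times$, and $\operatorname{val}g=\nu!\,Mh$. It follows that the function
$$\psi(w)=\operatorname{Vol}(h^{-1}(w))$$
is constructible, and that its integral over $\mathbb Q_{>0}$ is the volume of $\operatorname{Sym}^nS\setminus C_n(S)$.

Now replace each $p_\alpha$ by the unique point $p'_\alpha$ of the same ball such that
$$\phi(p'_\alpha)=c_\alpha+t\,(\phi(p_\alpha)-c_\alpha).$$
This preserves the barycentres and increases $h$ by $1$. For $w>0$ it defines a semialgebraic bijection $h^{-1}(w)\to h^{-1}(w+1)$. The inverse is given by the same formula with $t^{-1}$ in place of $t$, and it keeps each point in its ball because $w>0$.

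Thus $\psi(w+1)=\psi(w)$ for $w>0$. A constructible function is constant for large $w$, so $\psi$ is constant on $\mathbb Q_{>0}$. Its integral vanishes because $\chi'(\mathbb Q_{>0})=0$. ∎

### 3.3 Counting separated cycles

For $\gamma\in\Gamma$, let $S_\gamma=\mathcal X(R)\times\operatorname{trop}^{-1}(\gamma)$. This is a union of balls. Put
$$b=[\mathcal X_k](\mathbb L-1)^v,\qquad\zeta_b(q)=\sum_{n\geq0}b_nq^n.$$

**Lemma 3.3.1.** *For every $\gamma\in\Gamma$, we have $\operatorname{Vol}(C_n(S_\gamma))=b_n$.*

*Proof.* We have $S_\gamma=\mathcal Y(R)$ for the quasi-affine smooth model
$$\mathcal Y=\mathcal X\times_R\operatorname{Spec}R\big[(t^{-\gamma_1}y_1)^{\pm1},\dots,(t^{-\gamma_v}y_v)^{\pm1}\big].$$
The balls are the fibres of reduction to $\mathcal Y_k$. The group $\hat\mu$ acts on the torus coordinates of $\mathcal Y_k$ by characters, so $[\mathcal Y_k]=b$.

The relative configuration space $\operatorname{Conf}_\lambda(\mathcal Y/R)$ is the quotient of a smooth model by a free action of a finite group, and is again a smooth model. Since $R$ is strictly henselian, its $R$-points lift to tuples of points with pairwise distinct reductions. They are therefore exactly the separated cycles of type $\lambda$. Theorem 2.2.1 and (2.1.1) give
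$$\operatorname{Vol}(C_n(S_\gamma))=\sum_{\lambda\vdash n}[\operatorname{Conf}_\lambda(\mathcal Y_k)]=[\operatorname{Sym}^n\mathcal Y_k].$$
This equals $b_n$ by Lemma 2.1.1. ∎

Order $\mathbb Q^v$ lexicographically, and let $\Gamma^s_<\subset\Gamma^s$ be the set of strictly increasing tuples.

**Lemma 3.3.2.** *We have $\chi'(\Gamma^s_<)=\binom{\chi'(\Gamma)}{s}$.*

*Proof.* Put $c=\chi'(\Gamma)$. Inclusion and exclusion over the diagonals shows that the set of $s$-tuples of distinct points has bounded Euler characteristic $c(c-1)\cdots(c-s+1)$. This set is the disjoint union of $s!$ linearly isomorphic copies of $\Gamma^s_<$. ∎

*Proof of Theorem 1.3.1.* A separated cycle has distinct tropical positions $\gamma_1<\dots<\gamma_s$, carrying total multiplicities $n_1,\dots,n_s\geq1$. Fix $s$ and these multiplicities.

Multiplying together the torus coordinates of the points at each position defines a semialgebraic map to $(K^\times)^{vs}$. Its tropicalisation is $(n_1\gamma_1,\dots,n_s\gamma_s)$. The fibre over this point is $\prod_jC_{n_j}(S_{\gamma_j})$, which has volume $b_{n_1}\cdots b_{n_s}$ by Lemma 3.3.1. By Theorem 2.2.2 and Lemma 3.3.2, this part of $C_n(S)$ has volume
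$$\binom{\chi'(\Gamma)}s\,b_{n_1}\cdots b_{n_s}.$$
Summing over all choices and using Proposition 3.2.1, we obtain
$$\sum_n\operatorname{Vol}(\operatorname{Sym}^nS)\,q^n=\sum_{s\geq0}\binom{\chi'(\Gamma)}s(\zeta_b-1)^s=\zeta_b^{\chi'(\Gamma)}=\zeta_{\chi'(\Gamma)b}.$$
Since $\operatorname{Vol}(S)=\chi'(\Gamma)b$, this proves the first assertion. The second follows because every $K$-variety is defined over some $k((t^{1/r}))$. ∎

### 3.4 First consequences

**Corollary 3.4.1.** *In a smooth projective family over $k[[t]]$, if the geometric generic fibre has pointwise rational zeta function, then so does the special fibre.*

*Proof.* The ring homomorphism $\operatorname{Vol}$ sends the first series to the second. ∎

Let $\operatorname{Hilb}^n_0(\mathbb A^N)$ be the punctual Hilbert scheme. There are unique classes $\beta_i$, which are defined over $\mathbb Q$, such that
$$\sum_n[\operatorname{Hilb}^n_0(\mathbb A^N)]\,q^n=\prod_{i\geq1}\zeta_{\beta_i}(q^i).$$

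**Corollary 3.4.2.** *Let $k=\mathbb C$, and let $X$ be a smooth quasi-projective $K$-variety of dimension $N$. Then*
$$\sum_n\operatorname{Vol}[\operatorname{Hilb}^nX]\,q^n=\prod_{i\geq1}\zeta_{\beta_i\operatorname{Vol}[X]}(q^i).$$

*Proof.* The field $K$ is abstractly isomorphic to $\mathbb C$. By [GLM], the generating series of the classes $[\operatorname{Hilb}^nX]$ is $\prod_i\zeta_{\beta_i[X]}(q^i)$. We apply Theorem 1.3.1 to each factor. ∎

## 4 Stable birational perspective

Let $\mathrm{SB}_k$ be the monoid of stable birational types of $k$-varieties. By [LL03], sending a smooth connected projective variety to its type induces an isomorphism
$$\mathbf K(\mathrm{Var}_k)/(\mathbb L)\cong\mathbb Z[\mathrm{SB}_k].$$
The same holds over $K$. From now on, $\equiv$ denotes congruence modulo $\mathbb L$, and $\operatorname{Res}$ denotes Weil restriction.

### 4.1 Resolutions of symmetric powers

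The following result is due to Shein [Sh]. We include a proof for convenience.

**Proposition 4.1.1.** *Let $Y$ be a smooth geometrically connected projective variety over a field of characteristic zero, and let $W\to\operatorname{Sym}^nY$ be a projective resolution. Then $[W]\equiv[\operatorname{Sym}^nY]$.*

*Proof.* We first show that Weil restriction along a finite étale algebra $E/F$ preserves congruences between quasi-projective varieties. We use induction on the degree of $E$.

A partition $V=V_1\sqcup V_2$ induces a partition of $\operatorname{Res}V$ into $\operatorname{Res}V_1$, $\operatorname{Res}V_2$ and mixed pieces. The mixed pieces have the form
$$\operatorname{Res}_{E_1/F'}(V_1)_{E_1}\times_{F'}\operatorname{Res}_{E_2/F'}(V_2)_{E_2},$$
where $F'/F$ is finite and $E\otimes_FF'=E_1\times E_2$ with both factors nonzero.

If $[A]\equiv[A']$, there are varieties $B,B',C$ such that $A\sqcup(B\times\mathbb A^1)\sqcup C$ and $A'\sqcup(B'\times\mathbb A^1)\sqcup C$ are piecewise isomorphic. After restriction, every piece involving $B\times\mathbb A^1$ or $B'\times\mathbb A^1$ has class divisible by $\mathbb L$. Hence $[\operatorname{Res}(A\sqcup C)]\equiv[\operatorname{Res}(A'\sqcup C)]$. The mixed pieces on the two sides are congruent by induction, so $[\operatorname{Res}A]\equiv[\operatorname{Res}A']$.

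Next, by weak factorisation, the class modulo $\mathbb L$ of the fibre of a resolution over a point is independent of the resolution. Let $N=\dim Y$, and let $\Phi_m$ be the fibre over $m\cdot0$ of a resolution of $\operatorname{Sym}^m\mathbb A^N_{\mathbb Q}$.

A point of $\operatorname{Sym}^nY$ with residue field $F$ defines a cycle $\sum m_ip_i$ on $Y_F$, where the $p_i$ are distinct closed points with residue fields $E_i$. The addition map
$$\prod_i\operatorname{Res}_{E_i/F}\operatorname{Sym}^{m_i}Y_{E_i}\longrightarrow\operatorname{Sym}^nY_F$$
is étale at the $F$-point $(m_ip_i)_i$. Choosing étale coordinates at each $p_i$, we see that the fibre of $W$ over our point is congruent to $\prod_i[\operatorname{Res}_{E_i/F}(\Phi_{m_i})_{E_i}]$.

Assume inductively that $[\Phi_m]\equiv1$ for $m<n$. By the first step, the fibre of $W$ is congruent to $1$ at every scheme-theoretic point outside the small diagonal. On the small diagonal it is congruent to $[\Phi_n]$. Spreading out these congruences and using noetherian induction gives
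$$[W]-[\operatorname{Sym}^nY]\equiv[Y]\,([\Phi_n]-1).$$

Take $Y=\mathbb P^N_{\mathbb Q}$. Then $W$ is rational, since $\operatorname{Sym}^n\mathbb A^N$ is birational to a vector bundle over an open subset of $\operatorname{Sym}^n\mathbb A^1$. So $[W]\equiv1$. Also $[\operatorname{Sym}^nY]\equiv1$, because $\zeta_Y=\prod_{i=0}^N(1-\mathbb L^iq)^{-1}$. Thus $[\Phi_n]\equiv1$. This completes the induction, and the displayed formula proves the proposition. ∎

### 4.2 Decomposition of the diagonal

A smooth connected projective $k$-variety $Y$ *admits a decomposition of the diagonal* if its generic point is rationally equivalent on $Y_{k(Y)}$ to a $k$-point. Equivalently, the degree map $\operatorname{CH}_0(Y_F)\to\mathbb Z$ is an isomorphism for every extension $F/k$. This property depends only on the stable birational type (see [CTP]).

A product has this property exactly when both factors do. In one direction we move the two coordinates of the generic point successively, and in the other we push forward. Thus $\varepsilon$ is multiplicative on $\mathrm{SB}_k$. It defines a ring homomorphism $\mathbf K(\mathrm{Var}_k)\to\mathbb Z$ with $\varepsilon(\mathbb L)=0$.

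**Proposition 4.2.1.** *Let $Y$ be a smooth connected projective $k$-variety, and let $W$ be a projective resolution of $\operatorname{Sym}^nY$, with $n\geq1$. Then $\varepsilon(W)=\varepsilon(Y)$.*

*Proof.* The variety $\operatorname{Sym}^n(Y\times\mathbb P^1)$ is birational to $\operatorname{Sym}^nY\times\mathbb P^n$. We may therefore assume that $Y$ contains a copy of $\mathbb P^1$. We may also assume that $W$ contains the open set $U\subset\operatorname{Sym}^nY$ of reduced cycles.

Suppose that $\varepsilon(W)=1$. Let $\eta\in Y(k(Y))$ be the generic point, and choose distinct points $p_1,\dots,p_n\in Y(k)$. The two points
$$\eta+p_2+\dots+p_n,\qquad p_1+p_2+\dots+p_n$$
of $U$ are rationally equivalent on $W_{k(Y)}$. The closure in $W\times Y$ of the incidence correspondence sends a point of $U$ to the cycle which it represents. Hence $\eta$ is rationally equivalent to $p_1$, and $\varepsilon(Y)=1$.

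Conversely, suppose that $\varepsilon(Y)=1$. Let $F=k(U)$. The generic point $\xi\in U(F)$ is the sum of the conjugates of a point $\eta\in Y(E)$, where $[E:F]=n$. A primitive element of $E/F$ defines a point $\theta\in\mathbb P^1(E)\subset Y(E)$. By hypothesis, $\eta$ and $\theta$ are rationally equivalent on $Y_E$.

Weil transfer of cycles respects rational equivalence [Kar]. So the two corresponding $F$-points of $\operatorname{Res}_{E/F}Y_E$ are rationally equivalent. The addition map
$$\operatorname{Res}_{E/F}Y_E\dashrightarrow W_F$$
is a rational map of smooth projective varieties which is defined at both points. Applying its graph, we find that $\xi$ is rationally equivalent on $W_F$ to an $F$-point of $U\cap\operatorname{Sym}^n\mathbb P^1$. This set is open in $\mathbb P^n$, so that point is joined to a $k$-point by a rational curve defined over $F$. Hence $\varepsilon(W)=1$. ∎

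**Corollary 4.2.2.** *For every $a\in\mathbf K(\mathrm{Var}_k)$, we have $\varepsilon(\zeta_a(q))=(1-q)^{-\varepsilon(a)}$.*

*Proof.* It suffices to take $a=[Y]$ with $Y$ smooth, connected and projective. By Propositions 4.1.1 and 4.2.1, the left side is $1+\varepsilon(Y)(q+q^2+\cdots)$. This equals the right side for both values of $\varepsilon(Y)$. ∎

### 4.3 The irrationality criterion

As in [LL03], we pass from a multiplicative invariant of stable birational types to a monoid ring. Our invariant is an integer obtained from the degeneration.

*Proof of Theorem 1.3.2.* The ring homomorphism $\varepsilon\circ\operatorname{Vol}$ kills $\mathbb L$. It therefore induces a homomorphism of monoids
$$e\colon\mathrm{SB}_K\longrightarrow(\mathbb Z,\times).$$
Put $m=e(X)$, and let $W_n$ be a resolution of $\operatorname{Sym}^nX$. Proposition 4.1.1, Theorem 1.3.1 and Corollary 4.2.2 give
$$\sum_ne(W_n)\,q^n=\varepsilon\big(\zeta_{\operatorname{Vol}[X]}(q)\big)=(1-q)^{-m}.\tag{4.3.1}$$
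For $m\geq2$, the integers $e(W_n)=\binom{n+m-1}{m-1}$ are strictly increasing in $n$. This proves (1).

For (2), take an indeterminate $x_p$ for each prime $p$. Send a type $Y\in\mathrm{SB}_K$ to $\prod_px_p^{\operatorname{ord}_pe(Y)}$ if $e(Y)\neq0$, and to $0$ otherwise. This assignment is multiplicative, so it defines a ring homomorphism
$$\mu\colon\mathbf K(\mathrm{Var}_K)/(\mathbb L)\longrightarrow\mathbb Q(x_2,x_3,x_5,\dots).$$
By Proposition 4.1.1, $\mu[\operatorname{Sym}^nX]$ is the monomial attached to $\binom{n+m-1}{m-1}$. For every prime $p\geq m$, the monomial with $n=p-m+1$ involves $x_p$. The coefficients of $\mu(\zeta_X)$ therefore involve infinitely many indeterminates.

On the other hand, the coefficients of a rational series lie in the subfield generated by the finitely many coefficients of a numerator and a denominator. They involve only finitely many indeterminates. Thus $\mu(\zeta_X)$ is not rational. ∎

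*Remark 4.3.1.* Formula (4.3.1) holds for every value of $m$. For a smooth cubic hypersurface $X$ of dimension $N\geq1$, taking the third point on a secant line shows that $\operatorname{Sym}^2X$ is birational to $X\times\mathbb P^N$. Hence $m(m+1)/2=m$. Every degeneration of cubics therefore has $m\in\{0,1\}$.

## 5 Fano hypersurfaces

We now construct degenerations to which the criterion applies. They belong to the class of tropical degenerations studied in [NO], and correspond to cutting the Newton polytope into slabs of width one. With this choice, all the strata which may be irrational contribute with the same sign.

### 5.1 The degeneration

Let $k=\mathbb C$. Write $N=a+b\geq2$, with $a\geq0$ and $b\geq1$. Divide the coordinates of $\mathbb P^{N+1}$ into $x=(x_0,\dots,x_a)$ and $y=(y_0,\dots,y_b)$. For $0\leq j\leq d$, let $F_j(x,y)$ be a form of bidegree $(j,d-j)$, and choose all the coefficients algebraically independent over $\mathbb Q$. Put
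$$P=\mathbb P^a\times\mathbb P^b,\qquad Z_j=\{F_j=0\}\subset P.$$
The $Z_j$ are smooth and meet transversely. For $1\leq j\leq d-1$ they are ample divisors, hence nonempty and connected.

Define
$$X=\Big\{\sum_{j=0}^dt^{j^2}F_j(x,y)=0\Big\}\subset\mathbb P^{N+1}_K.\tag{5.1.1}$$
The coefficients of the $F_j$ are algebraically independent over $\mathbb Q(t)$. Those of (5.1.1) are therefore algebraically independent over $\mathbb Q$. In particular, $X$ is smooth.

**Proposition 5.1.1.** *We have*
$$\operatorname{Vol}[X]\equiv d-\sum_{j=1}^{d-1}[Z_j].$$
*Consequently, $\varepsilon(\operatorname{Vol}[X])-1$ is the number of indices $1\leq j\leq d-1$ for which $Z_j$ has no decomposition of the diagonal.*

*Proof.* The intersections of $X$ with $\{x=0\}$ and $\{y=0\}$ are the constant varieties
$$B_0=\{F_0=0\}\subset\mathbb P^b,\qquad B_d=\{F_d=0\}\subset\mathbb P^a.$$
They contribute $[B_0]+[B_d]$ to the volume. Since $Z_0=\mathbb P^a\times B_0$ and $Z_d=B_d\times\mathbb P^b$, this is congruent to $[Z_0]+[Z_d]$.

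The complement of these two linear subspaces is a $\mathbb G_m$-torsor $T\to P$. We apply Theorem 2.2.2 to $X\cap T$ and to the function
$$w=\min_i\operatorname{val}x_i-\min_l\operatorname{val}y_l,$$
which is piecewise the valuation of a ratio $x_i/y_l$.

Fix $w\in\mathbb Q$. We substitute $t^wx$ for $x$ in (5.1.1) and divide by the lowest power of $t$. This identifies the fibre over $w$ with the $R$-points of a flat hypersurface in $T_R$. Its special fibre is defined by the sum of those $F_j$ for which $j^2+jw$ is minimal. There are two cases.

*One index is minimal.* If this index is $j$, the special fibre is the restriction of $T$ to $Z_j$. It is smooth, of class $(\mathbb L-1)[Z_j]$. For $1\leq j\leq d-1$, this case occurs on a bounded open interval, where $\chi'=-1$. For $j=0$ and $j=d$, it occurs on an open half-line, where $\chi'=0$.

*Two indices are minimal.* This happens at $w=-(2j+1)$, for $0\leq j\leq d-1$, and the indices are $j$ and $j+1$. In a local trivialisation of $T$ with fibre coordinate $s$, the special fibre has equation $F_j+sF_{j+1}=0$. It is smooth because $Z_j$ and $Z_{j+1}$ meet transversely. It maps isomorphically to $P$ outside $Z_j\cup Z_{j+1}$, contains the whole torsor over $Z_j\cap Z_{j+1}$, and has no other points. Its class is therefore
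$$[P]-[Z_j]-[Z_{j+1}]+\mathbb L\,[Z_j\cap Z_{j+1}].$$

In both cases Theorem 2.2.1 shows that the volume of the fibre is the class of the special fibre. Adding the contributions, we find
$$\operatorname{Vol}[X]\equiv[Z_0]+[Z_d]+\sum_{j=1}^{d-1}[Z_j]+\sum_{j=0}^{d-1}\big(1-[Z_j]-[Z_{j+1}]\big)=d-\sum_{j=1}^{d-1}[Z_j].$$
Applying $\varepsilon$ gives the last assertion. ∎

### 5.2 Very general hypersurfaces

We use the following known results. None of these very general complex varieties admits a decomposition of the diagonal:

1. a hypersurface of bidegree $(2,2)$ in $\mathbb P^2\times\mathbb P^2$, by Hassett and Tschinkel [HT];
2. a hypersurface of bidegree $(2,2)$ in $\mathbb P^2\times\mathbb P^3$, by Hassett, Pirutka and Tschinkel [HPT];
3. a hypersurface of degree $\delta\geq4$ in projective space, of dimension between $3$ and $(\delta+1)2^{\delta-4}$, by Lange and Schreieder [LS], extending [Sch].

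The property is invariant under automorphisms of $\mathbb C$. These statements therefore apply to every member whose equation has algebraically independent coefficients.

*Proof of Theorem 1.3.3.* We choose the construction of Section 5.1 as follows.

- For $(d,N)=(4,4)$, take $(a,b)=(2,2)$. Then $Z_2$ is as in (1).
- For $(d,N)=(4,5)$, take $(a,b)=(2,3)$. Then $Z_2$ is as in (2).
- For $d\geq5$, take $(a,b)=(0,N)$. Then $Z_1$ has degree $d-1$ and dimension $N-1\leq d\cdot2^{d-5}$, so it is as in (3).

In each case Proposition 5.1.1 gives $\varepsilon(\operatorname{Vol}[X])\geq2$. Hence the hypersurface (5.1.1) satisfies both conclusions of Theorem 1.3.2.

Now let $X'$ be any very general complex hypersurface of the same degree and dimension. The field $K$ is algebraically closed and has the same transcendence degree over $\mathbb Q$ as $\mathbb C$. There is therefore a field isomorphism $\mathbb C\cong K$ taking the coefficients of an equation of $X'$ to those of (5.1.1). It identifies the Grothendieck rings, the symmetric powers and the stable birational types. Both conclusions follow for $X'$. ∎
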